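\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{pb}{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Diff}{\mathrm{Diff}(\mathbb C,0)}
\newcommand{\id}{\mathrm{id}}

\title{Analytic normal form and moduli of cuspidal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a normal form that is both unique and convergent for the cuspidal
(Bogdanov--Takens) singular points of analytic foliations and vector fields in
the plane. We deduce a complete analytic classification of cuspidal foliations.
In particular, the classes of generic cusps correspond bijectively to the
convergent series in one variable, and each coefficient is read on a finite jet.
This answers a problem left open by F.~Loray in \cite{Versal}. The main tool is
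a convergent $1$-form naturally attached to a pair of germs tangent to the
identity.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an odd integer $q\ge3$, give the weights $2$ and $q$ to the coordinates $x$
and $y$ of $\C^2$, and put
$$X_H=2y\partial_x+qx^{q-1}\partial_y .$$
This is the Hamiltonian vector field of the cusp $y^2=x^q$. We say that a germ of
vector field $X=X_H+P\partial_x+Q\partial_y$ is {\it adapted} if the monomials of
$P$ have weight $>q$ and those of $Q$ have weight $>2q-2$. A vector field, or the
foliation it defines, is {\it cuspidal} if it is adapted in suitable analytic
coordinates. For $q=3$ we get all germs with a non-zero nilpotent linear part and
a generic quadratic part. These are the first singular points one meets after
the elementary ones.

\begin{pb}\rm
Find a unique analytic form for cuspidal singularities, and describe their
analytic classes.
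\end{pb}

For resonant elementary singular points, the moduli were found by J.~Martinet and
J.-P.~Ramis \cite{MR1,MR2}. Unique analytic forms were obtained by F.~Loray
\cite{Versal} and by R.~Sch\"afke and L.~Teyssier \cite{ST} for saddle-nodes with
a central manifold. Teyssier \cite{Te} treated resonant saddles, using an
auxiliary parameter that depends on the germ.

For cusps, D.~Cerveau and R.~Moussu \cite{CM} reduced the problem to the
simultaneous conjugacy of two periodic elements of $\Diff$. They also proved that
formal equivalence implies analytic equivalence. A unique formal normal form was
given by Loray \cite{Lo}; see \cite{BS,SZ1,SZ2} for related forms and for vector
fields. Its coefficients therefore separate the analytic classes. However,
M.~Canalis-Durand and Sch\"afke \cite{CS} showed that it diverges in general (see
also \cite{SZ3}). So it gives no analytic representative, and it does not tell
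which sequences of invariants come from analytic germs. The Problem is raised in
the introduction of \cite{Versal}, where an attempt through elliptic fibrations
is seen to lose uniqueness. As far as we know, it has remained open.

Call a change of coordinates {\it strict} if it reads
$(x+\cdots,y+\cdots)$, where the dots have weight $>2$ and $>q$ respectively. We
start from the Li\'enard form of E.~Str\'o\.zyna and H.~\.Zo\l\c{a}dek \cite{SZ1},
recalled in Section \ref{S:lienard}. A cuspidal foliation is analytically
equivalent either to that of $X_H$ or to that of
\begin{equation}\label{E:pre}
Z_u=2\bigl(y-x^m(1+u(x))\bigr)\partial_x+qx^{q-1}\partial_y,
\qquad u=\sum_{i\ge1}u_ix^i,
\end{equation}
where $2m>q$ and $q\nmid m$. The pair $(q,m)$ is an invariant, the {\it type}.
The {\it generic cusp} has type $(3,2)$. We set
$$k=2m-q,\qquad I=\{i\ge1\ ;\ q\nmid i,\ q\nmid m+i\},\qquad
\|u\|=\sup_i|u_i|^{1/i}.$$
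Thus $u$ converges if and only if $\|u\|<\infty$. The word {\it equivalent} always
refers to foliations.

\begin{thm}\label{T:normal}
For each type $(q,m)$, there are a constant $C$ and a map
$u\mapsto N(u)=\sum N_i(u)x^i$ from $x\C[[x]]$ to itself, with $N\circ N=N$, having
the following properties.
\begin{enumerate}
\item $N_i$ is a real polynomial in $u_1,\dots,u_i$, of degree at most $i$ when
$u_j$ has degree $j$. The variable $u_i$ does not occur in $N_i-u_i$ if $i\in I$,
and does not occur in $N_i$ if $i\notin I$.
\item $Z_u$ and $Z_v$ are strictly formally equivalent if and only if
$N(u)=N(v)$. They are formally equivalent if and only if
$N(v)(x)=N(u)(\varepsilon x)$ with $\varepsilon^k=1$.
\item If $u$ converges, then so does $N(u)$, and
$$\|N(u)\|\le C\max(1,\|u\|).$$
In that case $Z_u$ is strictly analytically equivalent to $Z_{N(u)}$. The
equivalence is real if $u$ is real, and is holomorphic in any parameters on
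which $u$ depends holomorphically.
\end{enumerate}
\end{thm}

We call $u$ {\it normal} if $N(u)=u$. This amounts to the equations
\begin{equation}\label{E:graph}
u_i=N_i(u_1,\dots,u_{i-1})\qquad\text{for all } i\notin I .
\end{equation}
The classical formal reduction imposes $u_i=0$ for the same indices. Convergence
is thus obtained by replacing these zeros by universal polynomials. For the
generic cusp we have $k=1$, and no ambiguity at all is left.

\begin{cor}\label{C:versal}
A generic cusp is analytically equivalent to exactly one
$$2\bigl(y-x^2(1+u(x))\bigr)\partial_x+3x^2\partial_y$$
with $u$ convergent and normal. Any deformation of it through nilpotent
singularities is equivalent, holomorphically in the parameters, to exactly one
deformation inside this family.
\end{cor}

A formal class contains an analytic germ exactly when its normal form converges.
We now turn this criterion into free moduli, whose definition does not involve
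$N$. Write $u\sim_i v$ if $Z_u$ is strictly formally equivalent to some $Z_{v'}$
with $v'\equiv v \bmod x^{i+1}$. This is an algebraic condition on the two
$i$-jets. Given $u$, let $p_i\in x\C[x]$ be the polynomial of degree $\le i$ with
$u\sim_i p_i$ for which $\|p_i\|$ is least, and let $p_0=0$. Ties are broken by the
lexicographic order on the real and imaginary parts of the coefficients. For
$i\in I$, there turns out to be a unique $w_i\in\C$ such that
$$u\sim_i p_{i-1}+w_ix^i .$$
The {\it modulus} of $Z_u$ is $w=\sum_{i\in I}w_ix^i$. Like a Schur parameter in
function theory, $w_i$ measures how a jet departs from a preferred continuation
of the previous jet.

\begin{thm}\label{T:moduli}
The modulus is a bijection from the strict analytic classes of convergent forms
(\ref{E:pre}) onto the space of all convergent series $\sum_{i\in I}w_ix^i$. If
$\varrho$ is the least value of $\|u\|$ in the class, then
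$$\varrho\le\|w\|\le 2C\max(1,\varrho).$$
In particular, the analytic classes of generic cusps are in bijection with
$x^2\C\{x^3\}$.
\end{thm}

The time parametrization can be normalized as well.

\begin{thm}\label{T:time}
To each convergent normal $u$ is attached a linear operator
$\ell_u:\C\{x\}\to y\C\{y\}$ with the following property. Every complex cuspidal
vector field of type $(q,m)$ is analytically conjugate to a vector field
$$\frac{Z_u}{V(x)},\qquad u,V\in\C\{x\},\quad N(u)=u,\quad V(0)\neq0,\quad
\ell_u(V)=0.$$
Two such vector fields that are strictly conjugate are equal. A conjugacy class
contains at most $k$ of them, hence exactly one in the generic case.
\end{thm}

Two limits of these results should be stated. We have no closed formula for the
polynomials $N_i$: they come from a convergent iteration, which involves a
cut-off function chosen once for each type. And the $w_i$, unlike the $N_i$, are
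only semi-algebraic functions of the jets. We do not claim that they are
continuous.

Everything rests on a statement in one variable.

\begin{thm}\label{T:form}
Fix $k\ge1$ and $\tau\in\C\setminus\mathbb R$. Consider the pairs of elements of
$\Diff$ of the form
$$a=z+\alpha z^{k+1}\Bigl(1+\sum_{j\ge1}a_jz^j\Bigr),\qquad
b=z+\alpha z^{k+1}\Bigl(\tau+\sum_{j\ge1}b_jz^j\Bigr),$$
with $\alpha\ne0$. One can attach to each of them a convergent $1$-form
$$\theta_{a,b}=\Bigl(1+\sum_{j\ge1}\theta_jz^j\Bigr)\frac{dz}{\alpha z^{k+1}}$$
in such a way that:
\begin{enumerate}
\item $\theta_{a,b}=\psi^*\theta_{\psi a\psi^{-1},\psi b\psi^{-1}}$ for all
$\psi\in\Diff$;
\item $\theta_{a,b}$ is holomorphic in parameters, and $\theta_j$ is a homogeneous
polynomial of degree $j$ in $\alpha$ (of degree $k$) and the $a_i,b_i$ (of degree
$i$).
\end{enumerate}
There is also a linear operator $L_{a,b}$, from pairs of meromorphic germs to
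germs of meromorphic $1$-forms, such that
$$L_{a,b}(T\circ a-T,\ T\circ b-T)=dT\qquad\text{for all }T\in\C\{z\}.$$
\end{thm}

The germs $a$ and $b$ need not commute, and need not preserve $\theta_{a,b}$. Here
is the idea. Near a point $z\neq0$, at the scale $z^{k+1}$, they look like two
generators of a lattice. A small chart at $z$ can thus be carried by finitely
many words in $a,b$ over a much larger disc. We patch these copies and close up
the disc into a Riemann sphere. Uniformization then gives a new chart on a
{\it larger} domain. This operation is a contraction, and its fixed point is a
chart depending on $(a,b,z)$ alone. The differential of that chart at $z$ is
$\theta_{a,b}(z)$. Applied to the holonomy of a cusp, this singles out a
coordinate on a transversal curve. The gluing method of \cite{Versal,Prep} extends
it to coordinates on the plane.

Theorem \ref{T:form} is proved in Sections \ref{S:gluing} and \ref{S:form}, which
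do not use the previous ones.

\section{Li\'enard forms and their holonomy}\label{S:lienard}

This section is essentially known \cite{CM,SZ1,Prep}. We give proofs because we
need to keep track of the coordinate on the axis $\{x=0\}$.

Put $\delta_s(x,y)=(s^2x,s^qy)$, $X^s=s^{2-q}\delta_s^*X$ and
$\Psi^s=\delta_s^{-1}\circ\Psi\circ\delta_s$. Then $X$ is adapted if and only if
$X^s$ is holomorphic at $s=0$ with $X^0=X_H$. Likewise $\Psi$ is strict if and only
if $\Psi^s$ is holomorphic at $s=0$ with $\Psi^0=\id$. The constructions of this
section are holomorphic in parameters and commute with these rescalings. A
change of order $s^n$ in the rescaled data thus gives a change of order $s^n$ in
the result. Hence they extend to formal data, by truncation.

A {\it Li\'enard form} is a vector field
$$X_F=2(y-F(x))\partial_x+qx^{q-1}\partial_y,\qquad F=\sum_{2n>q}F_nx^n .$$
We have $(X_F)^s=X_{F^s}$ with $F^s=\sum s^{2n-q}F_nx^n$. Accordingly, we give $F_n$
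the odd degree $2n-q$.

\begin{lem}\label{L:lienard}
The foliation of an adapted vector field $X$ is brought to a Li\'enard form by a
strict analytic change of coordinates that fixes every point of $\{x=0\}$. This
change is holomorphic in parameters, and is real if $X$ is real.
\end{lem}

\begin{proof}
The function $X(x)$ restricts to $2y+O(y^2)$ on the axis, so $X$ is transverse to
the punctured axis. Near the latter, there is a unique first integral $v$ with
$v(0,y)=y$. Use $(x,v)$ to glue a neighborhood of the disc $\{x=0,\ |y|<\epsilon\}$
to $(\C,0)\times\{\epsilon/2<|v|\le\infty\}$. We get a family of Riemann spheres
over $x\in(\C,0)$, whose germ does not depend on $\epsilon$. A holomorphic family
of spheres is locally trivial, whatever the dimension of the base \cite{FG}.
There is thus a unique fibre coordinate $Y$ such that $Y=v+O(1/v)$ at $v=\infty$.
It is holomorphic in $x$ and in the parameters, and $Y=y$ for $x=0$.

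Consider the slope $dY/dx$ of the leaves. In the second chart it equals
$\partial_xY(x,v)$, which is holomorphic and vanishes at $v=\infty$. In the first
chart it equals $X(Y)/X(x)$. The denominator has a single simple zero on each
fibre, say at $Y=F(x)$. Therefore
$$\frac{dY}{dx}=\frac{G(x)}{2(Y-F(x))}$$
with $G$ holomorphic. By uniqueness, the construction commutes with $\delta_s$ and
with complex conjugation. Apply it to the family $X^s$. For $s=0$ we find
$v=\sqrt{y^2-x^q}$, $Y=y$, $F=0$ and $G=qx^{q-1}$. Hence, for $X$ itself, $Y-y$ and
$F$ have weight $>q$, and $G=qx^{q-1}+\cdots$. It remains to replace $x$ by
$(\int_0^xG)^{1/q}=x+\cdots$.
\end{proof}

Put $\omega=e^{2i\pi/q}$ and $g(s)=\omega s$. Let $\mathcal G$ be the group of the
germs tangent to the identity that commute with $g$. They read
$$\psi(s)=s\Bigl(1+\sum_{j>0,\ q\mid j}\psi_js^j\Bigr),$$
and we give $\psi_j$ the degree $j$.

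Let $\gamma$ be the real arc $\{y^2-x^q=1,\ x\le0\}$, oriented from $(0,1)$ to
$(0,-1)$. It lies in a leaf of $X_H$. For $X$ adapted and $s$ small, follow the leaf
of $X^s$ through $(0,1)$ along $\gamma$. It returns to the axis at a point
$(0,-\eta(s))$, where $\eta$ is holomorphic and $\eta(0)=1$. Set
$$f(s)=-s\,\eta(s)^{1/q}=-s\Bigl(1+\sum_{j\ge1}f_js^j\Bigr).$$
So a leaf of $X$ joins $(0,s^q)$ to $(0,f(s)^q)$ along a path close to
$\delta_s(\gamma)$. The arc $\delta_{-s}(\gamma)$ is the same arc run backwards,
whence $f\circ f=\id$. The pair $(f,g)$ generates the projective holonomy group
of \cite{CM}.

Let $\Psi$ be a strict equivalence between adapted vector fields $X$ and
$\tilde X$. The point $\Psi^s(0,1)$ is close to $(0,1)$, so a short path in its leaf
for $\tilde X^s$ joins it to the axis. In the original scale, this path joins
$\Psi(0,s^q)$ to a point $(0,\psi(s)^q)$ with $\psi(s)=s+\cdots$. As $\delta_\omega$
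fixes the axis pointwise, we have $\psi\in\mathcal G$. Now take the image by
$\Psi^s$ of the path defining $f$, and complete it by the short paths at both ends.
The result lies in a leaf of $\tilde X^s$ and is close to $\gamma$. Hence
\begin{equation}\label{E:conj}
\tilde f=\psi\circ f\circ\psi^{-1}.
\end{equation}
We say that $\Psi$ {\it induces} $\psi$.

\begin{lem}\label{L:involution}
For $X=X_F$, the coefficient $f_j$ is a real homogeneous polynomial of degree $j$
in the $F_n$, and
$$f_{2n-q}=e_nF_n+(\text{a polynomial in the }F_l,\ l<n),\qquad e_n\ne0 .$$
The map $F\mapsto f$ is a bijection from formal Li\'enard forms onto formal
involutions with multiplier $-1$.
\end{lem}

\begin{proof}
The first assertion follows from the analytic dependence of the leaves on the
coefficients $s^{2n-q}F_n$ of $F^s$. Along a leaf of $X_{F^s}$ we have
$d(y^2-x^q)=2F^s(x)\,dy$. So $\eta^2-1=2\int F^s\,dy$, which gives
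$e_n=\frac1q\int_\gamma x^n\,dy$. This is non-zero, since $x^n$ and $dy$ keep a
constant sign on $\gamma$. The $f_j$ with $j$ odd are thus arbitrary, and they
determine $F$.

They also determine the involution. Indeed, if $f\circ f=\id$ and
$\tilde f=f+ts^{j+1}+\cdots$ with $j$ even, then
$\tilde f\circ\tilde f=s-2ts^{j+1}+\cdots$.
\end{proof}

For $\psi$ in $\mathcal G$ or in its formal completion, let $\psi*F$ be the series
whose involution is $\psi\circ f\circ\psi^{-1}$. This is a group action. The
coefficient of $x^n$ in $\psi*F$ is a real homogeneous polynomial of degree $2n-q$
in the $\psi_j$ and the $F_l$. In particular, the action preserves congruences
modulo any power of $x$.

\begin{lem}\label{L:action}
\begin{enumerate}
\item $X_F$ and $X_{\tilde F}$ are strictly formally equivalent if and only if
$\tilde F=\psi*F$ for some formal $\psi$.
\item If $F$ and $\psi$ converge, then so does $\psi*F$, and $X_F$ is strictly
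analytically equivalent to $X_{\psi*F}$. The equivalence is holomorphic in
parameters, and is real for real data.
\item Any formal equivalence between Li\'enard forms is the composite of a strict
one and of some $\delta_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), write $\psi(s)^q=h(s^q)$. The strict map $(x,h(y))$ induces $\psi$. Follow
it by the change of Lemma \ref{L:lienard}, which induces the identity. By
(\ref{E:conj}) and Lemma \ref{L:involution}, we arrive at $X_{\psi*F}$. Assertion
(1) is the formal version of (2) and of (\ref{E:conj}).

For (3), put $\Omega_F=2(y-F)dy-qx^{q-1}dx$. Let $\Psi=(\Psi_1,\Psi_2)$ satisfy
$\Psi^*\Omega_{\tilde F}=U\Omega_F$, with $U$ a unit. The linear terms show that
$\Psi_2$ has linear part $c_2y$ with $c_2^2=U(0)$. Hence
$\Psi_1(x,0)=c_1x+\cdots$ with $c_1\ne0$. On $\{y=0\}$ we get
$$2\bigl(\Psi_2-\tilde F(\Psi_1)\bigr)\partial_x\Psi_2
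=q\bigl(\Psi_1^{q-1}\partial_x\Psi_1-Ux^{q-1}\bigr).$$
Let $n$ be the order of $\Psi_2(x,0)$. If $2n<q$, the left side has order
$2n-1<q-1$, which is impossible. So $2n>q$, the left side is $O(x^q)$, and
$c_1^q=c_2^2$. Thus $(c_1,c_2)=(\lambda^2,\lambda^q)$ for some $\lambda$, and
$\delta_\lambda^{-1}\circ\Psi$ is strict.
\end{proof}

We can now reach the form (\ref{E:pre}). Let $F^0$ be the part of $F$ lying in
$\C\{x^q\}$. By homogeneity, its involution $f^0$ commutes with $g$. So
$\psi=(s-f^0)/2$ belongs to $\mathcal G$. It satisfies $\psi\circ f^0=-\psi$, that is
$\psi*F^0=0$. If $F=F^0$, the foliation is equivalent to that of $X_H$. Otherwise
$F=F^0+cx^m+\cdots$ with $c\ne0$ and $q\nmid m$, and then $\psi*F=cx^m+\cdots$.
Finally, $\delta_\lambda$ changes $cx^m(1+u(x))$ into
\begin{equation}\label{E:scale}
\lambda^kc\,x^m\bigl(1+u(\lambda^2x)\bigr).
\end{equation}
We can thus make $c=1$. This also works over the reals, as $k$ is odd.

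\section{Proof of Theorem \ref{T:normal}}\label{S:normal}

It is convenient to keep the constant $c$ and to write $F=cx^m(1+u)$. Grade the
ring $\mathcal A=\C[c,u_1,u_2,\dots]$ by $\deg c=k$ and $\deg u_i=2i$. This agrees
with the degrees of the $F_n$. Note that $c$ is the only variable of odd degree.

\subsection*{A natural coordinate on the axis}
Let $f$ be the involution of $X_F$, and put
\begin{equation}\label{E:ab}
a=f\circ g\circ f\circ g^{-1},\qquad b=g^{-1}\circ a\circ g .
\end{equation}
From $f=-s-e_mc\,s^{k+1}+\cdots$ we get
$$a=s+\alpha s^{k+1}+\cdots,\qquad b=s+\alpha\omega^ks^{k+1}+\cdots,\qquad
\alpha=e_m(\omega^{-k}-1)c .$$
In particular, $m$ and $c$ are invariant under strict equivalence. As $q$ is odd
and does not divide $k$, the number $\tau=\omega^k$ is not real. So Theorem
\ref{T:form} applies.

The coefficient of $s^{k+1+j}$ in $a$ or in $b$ is homogeneous of degree $k+j$ in
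$\mathcal A$. It is divisible by $c$, because $a=b=\id$ for $c=0$. Hence $a_j$, $b_j$
and $\theta_j$ are homogeneous elements of degree $j$ of $\mathcal A$.

Let $\theta'$ be the component of $\theta_{a,b}$ on which $g^*$ acts as
multiplication by $\omega^{-k}$. It consists of the terms with $q\mid j$, so it has
no residue. There is a unique $\sigma_F\in\mathcal G$ such that
$\theta'=d\sigma_F/(\alpha\sigma_F^{k+1})$, namely
$$\sigma_F=s\Bigl(1+\sum_{j>0,\ q\mid j}\frac{k}{k-j}\,\theta_js^j\Bigr)^{-1/k}.$$
This germ converges and is holomorphic in parameters. Its coefficient of
$s^{j+1}$ is homogeneous of degree $j$ in $\mathcal A$.

For $\psi\in\mathcal G$, the operator $\psi^*$ commutes with $g^*$. So Theorem
\ref{T:form}(1) gives
\begin{equation}\label{E:equiv}
\sigma_F=\sigma_{\psi*F}\circ\psi
\end{equation}
whenever $\psi*F$ again starts with $cx^m$. This relation is linear in $\sigma$. We
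may therefore replace $\sigma_F$ by
$\frac12\bigl(\sigma_F+\overline{\sigma_{\bar F}}\bigr)$, where the bar conjugates
the Taylor coefficients. All the above properties persist, and the coefficients
of $\sigma_F$ are now real polynomials. These polynomials define $\sigma_F$ for
formal $F$ as well. By truncation, (\ref{E:equiv}) holds for formal $F$ and $\psi$.

\subsection*{The normal form}
Consider $\sigma_F*F$. Its coefficient of $x^n$ is homogeneous of odd degree $2n-q$
in $\mathcal A$. It is therefore divisible by $c$, and it vanishes for $n<m$. As $c$
is a strict invariant, we can write
$$\sigma_F*F=cx^m\Bigl(1+\sum_{i\ge1}N_ix^i\Bigr),$$
with $N_i\in\mathcal A$ real and homogeneous of degree $2i$. We define $N$ by setting
$c=1$. The first sentence of (1) follows.

By (\ref{E:equiv}) we have $\sigma_{\psi*F}*(\psi*F)=\sigma_F*F$. So, by Lemma
\ref{L:action}(1), $N$ is constant on each strict formal class and takes its value
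in that class. This gives $N\circ N=N$ and the first half of (2).

The second half follows from Lemma \ref{L:action}(3) and from (\ref{E:scale}).
Indeed, the condition $c=1$ forces $\lambda^k=1$. Then $\lambda^2$ runs over all
$k$-th roots of unity, and $N$ commutes with the substitution $x\mapsto\lambda^2x$
by homogeneity. Apart from the estimate, (3) follows from the convergence of
$\sigma_F$ and from Lemma \ref{L:action}(2).

\subsection*{The free coefficients}
By homogeneity, $N_i=\kappa_iu_i+(\text{terms without }u_i)$, where $\kappa_i$ is a
constant.

Let $i\in I$. Work modulo the ideal generated by $c^2$, $u_i^2$ and the $u_j$,
$j\neq i$. The non-constant monomials that survive have degrees $k$, $2i$ and
$2(m+i)-q$. None of these is a multiple of $q$. Hence $\sigma_F\equiv s$ and
$\sigma_F*F\equiv F$, so that $\kappa_i=1$.

Let $i\notin I$, and take $\psi=s+ts^{j+1}$ with $t\ne0$ and $j$ as follows. If
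$q\mid m+i$, we choose $j=k+2i$, an odd multiple of $q$. Then
$$\psi\circ f\circ\psi^{-1}=f+2ts^{k+2i+1}+\cdots .$$
If $q\mid i$, we choose $j=2i$. Then $\psi$ commutes with $s\mapsto-s$, and
$$\psi\circ f\circ\psi^{-1}=f-(2i-k)\,e_mc\,t\,s^{k+2i+1}+\cdots ,$$
where $2i\ne k$ by parity. In both cases, Lemma \ref{L:involution} shows that $\psi$
changes $u_i$ and keeps $c,u_1,\dots,u_{i-1}$. Since $N_i$ is invariant,
$\kappa_i=0$. This proves (1).

We also see that the equations (\ref{E:graph}) imply $N(u)=u$. Assume that
$N(u)\equiv u\bmod x^i$, with $i\in I$, and write $N_i(u)=u_i+d$. Then
$N_i(N(u))=u_i+2d$, and $N\circ N=N$ gives $d=0$.

\subsection*{The estimate}
We combine Baire's theorem with Bernstein's inequality, in the spirit of
\cite{PM}. Recall that a polynomial of degree $\le i$ which is bounded by $M$ on
$|t|\le r\le1$ is bounded by $Mr^{-i}$ at $t=1$.

The set $K=\{\|u\|\le1\}$ is compact for the product topology. It is the union of
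the closed subsets $K_M=\{u\in K\ ;\ \|N(u)\|\le M\}$, $M\in\mathbb N$. One of them has
an interior point. So, for some $n$, $u^0$ and $0<\epsilon<1$, it contains every $u$
such that
$$|u_j-u_j^0|\le\epsilon\quad(j\le n),\qquad |u_j|\le1\quad(j>n).$$
Given $u\in K$, replace $u_j$ by $u_j^0+t(u_j-u_j^0)$ for $j\le n$. Then $N_i$ becomes
a polynomial of degree $\le i$ in $t$, bounded by $M^i$ for $|t|\le\epsilon/2$. Hence
$|N_i|\le C^i$ on $K$, with $C=2M/\epsilon$.

If $\|u\|>1$, apply the same inequality to $t\mapsto N_i(u(tx))$ on the disc
$|t|\le1/\|u\|$. It gives $|N_i(u)|\le(C\|u\|)^i$. \qed

\subsection*{Proof of Corollary \ref{C:versal}}
The first assertion is the case $k=1$ of Theorem \ref{T:normal}. In a deformation
through nilpotent singularities, a linear change of coordinates makes the linear
part $2y\partial_x$ and the coefficient of $x^2\partial_y$ equal to $3$. It can be
chosen holomorphic in the parameters, and the family is then adapted. Apply Lemma
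\ref{L:lienard}. The coefficient $F_2$ stays non-zero, and (\ref{E:scale}) makes it
$1$. We conclude by Theorem \ref{T:normal}(3). \qed

\section{Proof of Theorem \ref{T:moduli}}

We first check that
\begin{equation}\label{E:jets}
u\sim_iv\quad\Longleftrightarrow\quad N(u)\equiv N(v)\bmod x^{i+1}.
\end{equation}
The direct implication follows from Theorem \ref{T:normal}(1) and (2). For the
converse, let $F$ and $\tilde F$ correspond to $u$ and $v$. The action of
$\sigma_{\tilde F}^{-1}$ preserves congruences. So
$\sigma_{\tilde F}^{-1}*(\sigma_F*F)\equiv\tilde F\bmod x^{m+i+1}$, as required.

The polynomials that compete for $p_i$ thus form a closed set. It contains the
truncation of $u$, so $p_i$ is well defined. It depends only on
$N_1(u),\dots,N_i(u)$, and
\begin{equation}\label{E:min}
\|p_i\|\le\|v\|\qquad\text{for every $v$ in the strict formal class of }u .
\end{equation}

Let $i\in I$. By Theorem \ref{T:normal}(1), we have
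$N_i(p_{i-1}+tx^i)=N_i(p_{i-1})+t$. So $w_i$ exists and is unique:
\begin{equation}\label{E:w}
w_i=N_i(u)-N_i(p_{i-1}).
\end{equation}
Let $i\notin I$. Then $N_i=N_i\circ N$ is a function of $N_1,\dots,N_{i-1}$. Hence
$u\sim_ip_{i-1}$, and we put $w_i=0$.

By (\ref{E:graph}), the numbers $N_i(u)$, $i\in I$, are arbitrary and classify the
strict formal classes. The system (\ref{E:w}) is triangular. So the modulus is a
bijection from strict formal classes onto formal series supported in $I$.

Assume that the class contains a convergent $v$. By (\ref{E:min}), (\ref{E:w}) and
Theorem \ref{T:normal}(3),
$$|w_i|\le|N_i(v)|+|N_i(p_{i-1})|\le2\bigl(C\max(1,\|v\|)\bigr)^i .$$
Thus $w$ converges and satisfies the upper bound.

Conversely, assume that $w$ converges. The polynomial $p_{i-1}+w_ix^i$ competes for
$p_i$, so
$$\|p_i\|\le\max\bigl(\|p_{i-1}\|,\ |w_i|^{1/i}\bigr).$$
By induction, $\|p_i\|\le\|w\|$ for all $i$. A subsequence of $(p_i)$ converges
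coefficientwise to a series $v$ with $\|v\|\le\|w\|$. Since $N_j(p_i)=N_j(u)$ for
$j\le i$, we get $N(v)=N(u)$. The class therefore contains the convergent series
$v$, and $\varrho\le\|w\|$.

Finally, by Theorem \ref{T:normal}(3), the convergent members of a strict formal
class form a single strict analytic class. \qed

\section{Proof of Theorem \ref{T:time}}

Fix a convergent normal $u$. Write $Z=Z_u$, and let $dt$ be its time form on the
leaves. Let $f,a,b$ be as in (\ref{E:ab}). For $U\in\C\{x,y\}$, consider the period
$$\pi_U(s)=\int U\,dt$$
along the path from $(0,s^q)$ to $(0,f(s)^q)$ that defines $f$. Rescaling shows that
$s^{q-2}\pi_U$ is holomorphic. If $V=x^n+\cdots\in\C\{x\}$, then
$$\pi_V=s^{2n+2-q}\Bigl(\int_\gamma x^n\,dt_H+O(s)\Bigr),$$
where $dt_H$ is the time form of $X_H$. The integrand is real and has a constant
sign. Hence $V\mapsto\pi_V$ is injective on $\C\{x\}$.

Put $\pi'=\pi_U\circ g\circ f\circ g^{-1}+\pi_U\circ g^{-1}$. Expand
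$L_{a,b}(\pi',\pi'\circ g)=\sum_jl_js^{j-1}ds$, and set
$$\ell_u(U)=\sum_{n\ge1}\frac{l_{qn}}{qn}\,y^n\ \in\ y\C\{y\}.$$
This is linear in $U$. Suppose that $\pi_U=T\circ f-T$, where $T(s)=T_0(s^q)$ and $T_0$
is holomorphic. Since $T\circ g=T$, we get $\pi'=T\circ a-T$ and
$\pi'\circ g=T\circ b-T$. Theorem \ref{T:form} then gives
\begin{equation}\label{E:ell}
\ell_u(U)=T_0-T_0(0).
\end{equation}
In particular, $\ell_u(Z(S))=S(0,y)-S(0,0)$ for all $S\in\C\{x,y\}$.

\subsection*{Existence}
By Theorem \ref{T:normal}, the given vector field is conjugate to some $Z/U$, with
$u$ normal and $U$ a unit. Near a small annulus in the axis $\{x=0\}$, solve
$$Z(S_0)=-U,\qquad S_0(0,y)=-\ell_u(U)(y).$$
Split the Laurent expansion in $y$ as $S_0=S+S_-$, where $S_-$ collects the negative
powers. The function
$$V=U+Z(S)=-Z(S_-)$$
is holomorphic inside the annulus, by the first expression. By the second, it is
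holomorphic and bounded outside, up to $y=\infty$. So $V$ depends on $x$ only. We
have $V(0)=U(0)$, and $\ell_u(V)=0$ by (\ref{E:ell}).

The map $p\mapsto\exp\bigl(S(p)Z/U\bigr)(p)$ is tangent to the identity and preserves
each leaf. It pulls the time form $U\,dt$ back to $U\,dt+dS=V\,dt$. It therefore
conjugates $Z/V$ to $Z/U$.

\subsection*{Uniqueness}
Let a strict analytic $\Psi$ send $Z_u/V$ to $Z_v/\tilde V$, both as in the
statement. Then $u=v$ by Theorem \ref{T:normal}. By (\ref{E:equiv}), $\Psi$ induces
the identity. So a short path in a leaf joins $(0,s^q)$ to $\Psi(0,s^q)$. Let $T(s)$
be the integral of $\tilde V\,dt$ along it.

We have $T\circ g=T$, and $s^{q-2}T$ is holomorphic. Hence $T=T_0(s^q)$ with $T_0$
holomorphic. Since $\Psi$ preserves time, $\pi_{V-\tilde V}=T\circ f-T$. As
$\ell_u(V-\tilde V)=0$, formula (\ref{E:ell}) shows that $T$ is constant. Thus
$\pi_{V-\tilde V}=0$, and $V=\tilde V$.

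An arbitrary conjugacy between two such forms is strict up to some
$\delta_\lambda$ with $\lambda^k=1$. A class therefore contains at most $k$ of them.
\qed

\section{Gluing lemmas}\label{S:gluing}

Fix $\tau\notin\mathbb R$ and put $\Lambda=\mathbb Z+\tau\mathbb Z$. We write $D_R$
for the disc $\{|\zeta|<R\}$, and $\mathcal B_R$ for the Banach space of bounded
holomorphic functions on it. Choose a smooth function $\beta\ge0$ with compact
support such that
$$\sum_{\lambda\in\Lambda}\beta(\zeta+\lambda)=1 .$$
Choose $r\ge2$ such that this support lies in $D_{r-1}$. Put
$E=\{\varphi\in\mathcal B_r\ ;\ \varphi(0)=0\}$.

We consider pairs $(A,B)\in\mathcal B_R^2$ close to $(A_0,B_0)=(\zeta+1,\zeta+\tau)$.
For $\lambda=n_1+n_2\tau$ with $|\lambda|\le5r$, put
$G_\lambda=A^{n_1}\circ B^{n_2}$. Fix $R$ so large that these finitely many words can
be computed on $D_{5r}$, letter by letter, without leaving $D_{R/2}$. Then
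$G_\lambda\in\mathcal B_{5r}$ is holomorphic in $(A,B)$ and is close to
$\zeta+\lambda$.

For a continuous function $h$ on the circle $|\zeta|=4r$, define $\mathcal Ch\in E$ by
$$\mathcal Ch(p)=\frac1{2i\pi}\int_{|\zeta|=4r}h(\zeta)
\Bigl(\frac1{\zeta-p}-\frac1\zeta\Bigr)d\zeta .$$
The kernel equals $p/(\zeta(\zeta-p))$ and $|p|<r$. Hence
\begin{equation}\label{E:third}
\sup|\mathcal Ch|\le\tfrac13\sup|h| .
\end{equation}

We use the theorem of Ahlfors and Bers \cite{AB} in the following form. Let
$\mu\in L^\infty$ be small and supported in $\overline D_{4r}$. Then there is a unique
quasiconformal homeomorphism $W$ of $\C$ such that $W_{\bar\zeta}=\mu W_\zeta$ and
$W=\zeta+O(1/\zeta)$ at infinity. Moreover, $W-\zeta$ is holomorphic in $\mu$ for the
uniform norm.

\begin{lem}\label{L:chart}
There is a holomorphic function $\Theta$ near $(A_0,B_0)$ in $\mathcal B_R^2$, with
$\Theta(A_0,B_0)=1$, having the following property. Let $\chi\in\mathcal B_R$ fix $0$
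and satisfy $\chi\circ A=\tilde A\circ\chi$ and $\chi\circ B=\tilde B\circ\chi$ on
$D_{R/2}$. If both pairs are close enough to $(A_0,B_0)$, and $\chi$ to the identity,
then
$$\Theta(A,B)=\chi'(0)\,\Theta(\tilde A,\tilde B).$$
\end{lem}

\begin{proof}
{\it Patching.} Let $\varphi\in E$ be close to the identity. We look for a map $H$,
close to the identity in $C^1(\overline D_{4r})$, such that
\begin{equation}\label{E:H}
\sum_\lambda\beta(\zeta+\lambda)
\Bigl(\varphi\circ G_\lambda\bigl(H(\zeta)\bigr)-\lambda\Bigr)=\zeta .
\end{equation}
If $\beta(\zeta+\lambda)\ne0$, then $G_\lambda(H(\zeta))$ is close to $\zeta+\lambda$,
so it lies in $D_{r-1/2}$. The left side is thus well defined. It is holomorphic in
$(H,\varphi,A,B)$, with values in $C^1(\overline D_{4r})$. For
$(\varphi,A,B)=(\id,A_0,B_0)$ it equals $H$. The implicit function theorem gives a
unique solution $H$ near the identity, holomorphic in $(\varphi,A,B)$. Being
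$C^1$-close to the identity, $H$ is an embedding.

{\it Closing up the sphere.} Put $\mu=H_{\bar\zeta}/H_\zeta$ on $D_{4r}$ and $\mu=0$
outside. Let $W$ be the corresponding homeomorphism. Then $\Phi=W\circ H^{-1}$ is
holomorphic on $H(D_{4r})$ and continuous up to the boundary. It uniformizes the
sphere obtained by gluing $\{|\zeta|\ge4r\}$ to this domain by means of $H$. For
$|p|\le2r$, Cauchy's formula reads
\begin{equation}\label{E:cauchy}
\Phi(p)-p=\frac1{2i\pi}\int_{|\zeta|=4r}
\frac{W(\zeta)-H(\zeta)}{H(\zeta)-p}\,dH(\zeta).
\end{equation}
Hence $\mathcal T(\varphi,A,B)=\Phi-\Phi(0)$ is holomorphic in $(\varphi,A,B)$, with
values in $\mathcal B_{2r}$. By restriction we also view it in $E$. Clearly
$\mathcal T(\id,A_0,B_0)=\id$.

{\it Contraction.} We differentiate at $(\id,A_0,B_0)$ with respect to $\varphi$, in
a direction $v\in E$. Equation (\ref{E:H}) gives
$$\dot H=-\sum_\lambda\beta(\zeta+\lambda)\,v(\zeta+\lambda),
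\qquad\text{so}\qquad\sup|\dot H|\le\sup|v| .$$
Since $W-H$ vanishes at the base point, (\ref{E:cauchy}) gives
$\dot{\mathcal T}=\mathcal C(\dot W-\dot H)$. Now $\dot W$ is holomorphic outside
$\overline D_{4r}$ and vanishes at infinity, so $\mathcal C\dot W=0$. By
(\ref{E:third}), the derivative of $\mathcal T$ has norm at most $1/3$ on $E$.

By the implicit function theorem again, the equation
$\mathcal T(\varphi,A,B)=\varphi$ has a unique solution $\varphi_{A,B}$ near the
identity, holomorphic in $(A,B)$. As a value of $\mathcal T$, it extends to $D_{2r}$
and is close to the identity there. We set
$$\Theta(A,B)=\varphi_{A,B}'(0).$$

{\it Invariance.} Put $\tilde\varphi=\varphi_{\tilde A,\tilde B}$ and
$\varphi=\tilde\varphi\circ\chi$. Thanks to the extension to $D_{2r}$, $\varphi$ is an
element of $E$ close to the identity. We have
$\chi\circ G_\lambda=\tilde G_\lambda\circ\chi$. So, if $H$ solves (\ref{E:H}) for
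$(\varphi,A,B)$, then $\chi\circ H$ solves it for $(\tilde\varphi,\tilde A,\tilde B)$.
By uniqueness, $\tilde H=\chi\circ H$.

As $\chi$ is holomorphic, $\tilde\mu=\mu$. Hence $\tilde W=W$ and
$\Phi=\tilde\Phi\circ\chi$. Since $\chi(0)=0$, we obtain
$\mathcal T(\varphi,A,B)=\tilde\varphi\circ\chi=\varphi$. Therefore
$\varphi_{A,B}=\varphi_{\tilde A,\tilde B}\circ\chi$, and it remains to differentiate
at $0$.
\end{proof}

The next lemma is the linear counterpart.

\begin{lem}\label{L:linear}
For $(A,B)$ near $(A_0,B_0)$, there is a continuous linear form $\mathcal L_{A,B}$ on
$\mathcal B_{R/2}^2$, holomorphic in $(A,B)$, such that
$$\mathcal L_{A,B}(S\circ A-S,\ S\circ B-S)=S'(0)\qquad
\text{for all }S\in\mathcal B_R .$$
\end{lem}

\begin{proof}
We may assume $S(0)=0$. The operator
$$\mathcal KS=\mathcal C\Bigl(\sum_\lambda\beta(\zeta+\lambda)\,S\circ G_\lambda\Bigr)$$
only involves the restriction of $S$ to $D_r$. It is holomorphic in $(A,B)$, and has
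norm at most $1/3$ on $E$. For $S\in\mathcal B_R$ we have $\mathcal CS=S$ on $D_r$. Hence
$$S=-(1-\mathcal K)^{-1}\,\mathcal C\Bigl(\sum_\lambda\beta(\zeta+\lambda)
(S\circ G_\lambda-S)\Bigr)\qquad\text{on }D_r .$$
Telescope each $S\circ G_\lambda-S$ along the word $G_\lambda$. It becomes a finite
sum of terms $\pm(S\circ A-S)$ and $\pm(S\circ B-S)$, each composed with a subword.
Replace these two differences by arbitrary elements of $\mathcal B_{R/2}$, and take
the derivative at $0$. This defines $\mathcal L_{A,B}$.
\end{proof}

\section{Proof of Theorem \ref{T:form}}\label{S:form}

Write $a=z+\alpha z^{k+1}\hat a(z)$ and $b=z+\alpha z^{k+1}\hat b(z)$. For small
$z\neq0$, consider the affine chart $\iota_z(\zeta)=z+\alpha z^{k+1}\zeta$. In this
chart, $a$ and $b$ become
\begin{align*}
A_z(\zeta)&=\zeta+(1+\alpha z^k\zeta)^{k+1}\,\hat a(z+\alpha z^{k+1}\zeta),\\
B_z(\zeta)&=\zeta+(1+\alpha z^k\zeta)^{k+1}\,\hat b(z+\alpha z^{k+1}\zeta).
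\end{align*}
These formulas define a holomorphic map $z\mapsto(A_z,B_z)\in\mathcal B_R^2$ on a full
neighborhood of $z=0$. Its value at $0$ is $(\zeta+1,\zeta+\tau)$. We set
$$\theta_{a,b}=\Theta(A_z,B_z)\,\frac{dz}{\alpha z^{k+1}} .$$
This form converges and is holomorphic in parameters.

The coefficient of $z^j$ in $A_z$ or $B_z$ is a polynomial in $\zeta$. Its
coefficients are homogeneous of degree $j$ in $\alpha$ and the $a_i,b_i$.
Substituting into the Taylor expansion of $\Theta$ at $(A_0,B_0)$ proves (2).

For (1), let $(\tilde a,\tilde b)$ be the conjugate pair, so that
$\tilde\alpha=\alpha\,\psi'(0)^{-k}$. The map
$\chi_z=\tilde\iota_{\psi(z)}^{\,-1}\circ\psi\circ\iota_z$ fixes $0$ and conjugates
$(A_z,B_z)$ to $(\tilde A_{\psi(z)},\tilde B_{\psi(z)})$. Moreover
$$\chi_z'(\zeta)=\psi'(\iota_z(\zeta))\,
\frac{\alpha z^{k+1}}{\tilde\alpha\,\psi(z)^{k+1}}$$
tends to $1$ uniformly on $D_R$ as $z\to0$. So Lemma \ref{L:chart} applies for all
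small $z\ne0$. It gives
$$\frac{\Theta(A_z,B_z)}{\alpha z^{k+1}}
=\psi'(z)\,\frac{\Theta(\tilde A_{\psi(z)},\tilde B_{\psi(z)})}
{\tilde\alpha\,\psi(z)^{k+1}},$$
which is (1).

Finally, for meromorphic germs $t_1,t_2$, put
$$L_{a,b}(t_1,t_2)=\mathcal L_{A_z,B_z}(t_1\circ\iota_z,\ t_2\circ\iota_z)\,
\frac{dz}{\alpha z^{k+1}} .$$
The maps $z\mapsto t_i\circ\iota_z\in\mathcal B_R$ are meromorphic at $0$, and so is
this form. Lemma \ref{L:linear}, applied to $S=T\circ\iota_z$, gives the last
assertion. \qed

\section{Complements}

\subsection*{Other groups of germs}
Theorem \ref{T:form} applies to any subgroup of $\Diff$ that contains an element
$a=z+\alpha z^{k+1}+\cdots$, $\alpha\neq0$, and an element $h$ with
$h'(0)^k\notin\mathbb R$. One takes $b=h^{-1}\circ a\circ h$. This covers every
non-abelian group containing a germ with multiplier $e^{2i\pi t}$,
$t\in\mathbb R\setminus\mathbb Q$, with no arithmetic condition on $t$.

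As is classical, a change of coordinate tangent to the identity brings
$\theta_{a,b}$ to $(1+\nu z^k)\,dz/(\alpha z^{k+1})$. It is unique up to the flow of
the dual vector field. The conjugacy problem for such a marked group is thus
reduced to the action of a one-dimensional Lie group.

\subsection*{Three generators or more}
Fix quadratic polynomials $J_1,\dots,J_n\in\Diff$, with $n\ge3$. Assume that
$J_1'(0)\notin\mathbb R$, and that $J_1$ and $J_2$ do not commute modulo $z^3$.
Consider the tuples of germs $(h_1,\dots,h_n)$ having these $2$-jets. The group of
$2$-jets is the affine group, in which a non-commuting pair has a trivial
centralizer. So a conjugacy between two such tuples has the form $z+O(z^3)$.

Take for $a$ the commutator of $h_1$ and $h_2$, and put $b=h_1^{-1}\circ a\circ h_1$.
Here $k=1$. A unique $\sigma=z+O(z^3)$ brings $\theta_{a,b}$ to the above form, and it
depends on $(h_1,h_2)$ only. Conjugating the tuple by $\psi$ replaces $\sigma$ by
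$\sigma\circ\psi^{-1}$, and leaves $\sigma\circ h_3\circ\sigma^{-1}$ unchanged. Each
conjugacy class therefore contains exactly one tuple such that
$$\sigma\circ h_3\circ\sigma^{-1}=J_3\circ\sigma .$$
This equation determines $h_3$ and puts no condition on the other germs. So the
moduli are $n-1$ arbitrary convergent germs with the given $2$-jets, and they depend
holomorphically on parameters.

\subsection*{A remaining question}
Let $\mathcal N$ be the set of convergent normal forms of type $(3,2)$. By
(\ref{E:equiv}), the map $u\mapsto(\sigma_F,N(u))$ is a bijection from $x\C\{x\}$ onto
$\mathcal G\times\mathcal N$. It is polynomial on jets, and so is its inverse. Thus
the moduli space of generic cusps becomes holomorphically a space of convergent
series after multiplication by $\mathcal G$, which is such a space itself. We do not
know whether this factor can be cancelled, that is, whether a bijection like that
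of Theorem \ref{T:moduli} can be chosen holomorphic.

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors and L. Bers, {\it Riemann's mapping theorem for variable
metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem{BS} A. Baider and J. Sanders, {\it Further reduction of the
Takens--Bogdanov normal form}, J. Differential Equations 99 (1992), 205--244.

\bibitem{CS} M. Canalis-Durand and R. Sch\"afke, {\it Divergence and summability of
normal forms of systems of differential equations with nilpotent linear part},
Ann. Fac. Sci. Toulouse Math. (6) 13 (2004), 493--513.

\bibitem{CM} D. Cerveau and R. Moussu, {\it Groupes d'automorphismes de $(\C,0)$ et
\'equations diff\'erentielles $y\,dy+\cdots=0$}, Bull. Soc. Math. France 116 (1988),
459--488.

\bibitem{FG} W. Fischer and H. Grauert, {\it Lokal-triviale Familien kompakter
komplexer Mannigfaltigkeiten}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II
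(1965), 89--94.

\bibitem{Lo} F. Loray, {\it R\'eduction formelle des singularit\'es cuspidales de
champs de vecteurs analytiques}, J. Differential Equations 158 (1999), 152--173.

\bibitem{Versal} F. Loray, {\it Versal deformation of the analytic saddle-node},
arXiv:math/0403079 (2004).

\bibitem{Prep} F. Loray, {\it A preparation theorem for codimension-one foliations},
Ann. of Math. 163 (2006), 709--722.

\bibitem{MR1} J. Martinet and J.-P. Ramis, {\it Probl\`emes de modules pour des
\'equations diff\'erentielles non lin\'eaires du premier ordre}, Publ. Math. IH\'ES 55
(1982), 63--164.

\bibitem{MR2} J. Martinet and J.-P. Ramis, {\it Classification analytique des
\'equations diff\'erentielles non lin\'eaires r\'esonnantes du premier ordre}, Ann.
Sci. \'Ecole Norm. Sup. 16 (1983), 571--621.

\bibitem{PM} R. P\'erez-Marco, {\it Total convergence or general divergence in small
divisors}, Comm. Math. Phys. 223 (2001), 451--464.

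\bibitem{ST} R. Sch\"afke and L. Teyssier, {\it Analytic normal forms for convergent
saddle-node vector fields}, Ann. Inst. Fourier 65 (2015), 933--974.

\bibitem{SZ1} E. Str\'o\.zyna and H. \.Zo\l\c{a}dek, {\it The analytic and formal
normal form for the nilpotent singularity}, J. Differential Equations 179 (2002),
479--537.

\bibitem{SZ2} E. Str\'o\.zyna and H. \.Zo\l\c{a}dek, {\it The complete formal normal
form for the Bogdanov--Takens singularity}, Mosc. Math. J. 15 (2015), 141--178.

\bibitem{SZ3} E. Str\'o\.zyna and H. \.Zo\l\c{a}dek, {\it Analytic properties of the
complete formal normal form for the Bogdanov--Takens singularity}, Nonlinearity 34
(2021).

\bibitem{Te} L. Teyssier, {\it Analytic normal forms for planar resonant saddle vector
fields}, arXiv:2212.04300 (2022).

\end{thebibliography}

\end{document}
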